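# A Rose in the Mirror: Simple Venn Diagrams with Dihedral Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rotationally symmetric Venn diagram has dihedral symmetry if it is also its own mirror image. Mamakani and Ruskey conjectured that no simple diagram with $n>3$ curves has this property. We prove their conjecture for $n\equiv1\pmod 4$ and disprove it for every sufficiently large prime $n\equiv3\pmod4$. In particular, simple symmetric Venn diagrams exist for infinitely many $n$. The examples in the literature have at most 23 curves.

## 1 Introduction

An *$n$-Venn diagram* consists of $n$ simple closed curves in the plane, meeting in finitely many points, such that for each set of curves the points inside exactly those curves form a non-empty connected region. It is *simple* if no point lies on three curves, and *symmetric* if a rotation through $2\pi/n$ permutes the curves. A symmetric diagram has *dihedral symmetry* if some reflection also permutes the curves. The familiar three circles have all of these properties.

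Henderson observed in 1963 that symmetry forces $n$ to be prime [9, 16]. Griggs, Killian and Savage constructed symmetric diagrams for all primes [6], but neither their diagrams nor the refinements in [10] are simple. Simple symmetric diagrams have been found one prime at a time: for $n=5$ by Grünbaum [7], for $n=7$ by Grünbaum and by Edwards [5], for $n=11$ and $13$ by Mamakani and Ruskey [11, 12], and for $n=17$, $19$ and $23$ by Dzoba [4]. The search for a general construction is described in [14].

Mamakani and Ruskey noticed that their 11-curve diagram only just misses being mirror symmetric. They conjectured that no simple diagram with $n>3$ has dihedral symmetry [11]. We decide this question for all but finitely many $n$.

**Theorem 1.** *Let $n>3$ be prime.*

*(a) If $n\equiv1\pmod4$, then no simple $n$-Venn diagram has dihedral symmetry.*

*(b) If $n\equiv3\pmod4$ and $n$ is sufficiently large, then some simple $n$-Venn diagram has dihedral symmetry.*

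We work with the dual of the diagram, a spanning quadrangulation of the hypercube $Q_n$. We cut most of $Q_n$ into small subcubes and build a sparse random surface that follows the mirrors and reaches every subcube. We then expand the surface inside each subcube.

The expansion uses matching sequences of crossings on the two sides of a curve, as in the crosscut symmetry of [11]. Its smallest instance is the lens insertion of [4]. The subcubes come from the marker method of symbolic dynamics [8], and our use of optional parts follows the absorption method [13].

## 2 Dihedral symmetry

Let $n=2m+1$. Label the curves by the *letters* $\mathbb Z_n$ so that the rotation acts as $i\mapsto i+1$ and a reflection acts as $\rho:i\mapsto-i$. These generate a group $G$ of order $2n$. Regions are subsets of $\mathbb Z_n$, that is, vertices of $Q_n$, and $\oplus$ denotes symmetric difference. A *palindrome* is a set fixed by some reflection. Every other set has a *free* orbit, of size $2n$.

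*Proof of Theorem 1(a).* On the sphere, the mirror of $\rho$ is a circle. It meets exactly the regions fixed by $\rho$, and it meets each in one arc because regions are discs. The curves through a point of the mirror form a $\rho$-invariant set of size at most two. Hence consecutive regions differ by $\{0\}$ or by a pair $\{\pm k\}$.

No region has two edges on the same curve [2]. So the outermost and innermost regions each have one edge on curve $0$, and $\rho$ fixes these edges. They account for both points where curve $0$ meets the mirror. The mirror therefore contains a Hamilton path from $\{0\}$ to $\mathbb Z_n$ in the $m$-cube
$$\mathcal P=\{x:\rho x=x,\ 0\in x\}.$$
This path has $2^m-1$ steps and joins antipodal vertices, so $m$ is odd. ∎

From now on $m$ is odd and $n$ is large. A *mirror path* is a Hamilton path of $\mathcal P$ from $\{0\}$ to $\mathbb Z_n$ with first direction $\pm1$ and last direction $\pm m$. Subdivide each step from $x$ to $x\oplus\{\pm k\}$ by a *side vertex*, either $x\oplus k$ or $x\oplus(-k)$. Take $p=\{0,1\}$ as the first side vertex and $\mathbb Z_n\setminus\{-m\}$ as the last. The part of the resulting path from $p$ to $q=\mathbb Z_n\setminus\{\pm m\}$ is a *border*.

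Let $\tau x$ be the complement of $\{-m-i:i\in x\}$. Then $\tau$ exchanges $p$ and $q$, and it conjugates $\rho$ to $i\mapsto 1-i$.

A *patch* is a quadrangulated disc whose vertices are labelled so that every face is a square of $Q_n$. Joining the midpoints of opposite edges gives *strands*. Each strand crosses edges of a single letter.

**Lemma 1.** *Let $Z,Z'$ be borders and let $\Delta$ be a patch with boundary $Z\cup\tau Z'$. Suppose that*

*(i) apart from the vertices of the two mirror paths, the vertices of $\Delta$ form a transversal of the free orbits;*

*(ii) the strands form a single path when the two strand ends at each subdivided boundary step are joined.*

*Then there is a simple $n$-Venn diagram with dihedral symmetry.*

*Proof.* Take a sector of angle $\pi/n$, with $\mathbb Z_n$ at the apex and $\emptyset$ at infinity. Place the vertices of the first mirror path along one ray, and the $\tau$-images of the vertices of the second along the other. Draw $\Delta$ between them. Add the paths $\emptyset,\{0\},p$ and $q,\mathbb Z_n\setminus\{-m\},\mathbb Z_n$, whose extreme edges lie on the rays.

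The rest of the sector consists of triangles, one for each step of a mirror path. Repeated reflection turns these into squares and gives a $G$-invariant quadrangulation of the sphere. By (i), every label occurs once. By (ii), every closed strand crosses one of the edges from $\emptyset$ to a singleton. So there is exactly one strand for each letter, and these strands form the diagram. ∎

## 3 Sweeps and ladders

A path in $Q_n$ is given by a base vertex and a word. Exchanging two adjacent distinct letters attaches a square and replaces one vertex. A *sweep* is a sequence of exchanges that never produces a vertex already seen. Its vertex set includes the initial path.

For distinct letters $w_i$, the *ladder* $(u;w_1\cdots w_\ell)$ is the product of the path $(u;w_2\cdots w_\ell)$ with an edge of letter $w_1$, called the *rung*. To *rebuild* a ladder in a patch, sweep its two sides so that they end with the same word. Then replace the ladder by the two sweeps and the ladder between their final paths. Rebuilding preserves the boundary and the connections of the strands, creates no closed strand, and adds an even number of vertices.

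We use two special cases. A ladder with three letters misses one edge of its cube, called its *domino*, and one exchange on each side adds that edge. Moving $w_2$ to the end on both sides of any ladder gives the two ladders
$$(u;w_2\cdots w_\ell)\quad\text{and}\quad(u\oplus w_1;w_2\cdots w_\ell).\tag{1}$$
Either of these extends, through the square that joins them, to a ladder with word $w_2\cdots w_\ell w_1$.

**Lemma 2.** *Let $P_0$ be a geodesic or a ladder spanning a subcube $K_0$, and let $K_i$ be a facet of $K_{i-1}$ for $1\le i\le j$. Obtain $P_i$ by projecting the base to $K_i$ and deleting the letters that are constant on $K_i$. Then $P_0$ can be swept or rebuilt, in $j$ stages, so that the result contains $P_j$ and has no other vertex in $K_j$.*

*Proof.* At stage $i$, move the deleted letter to the front or back of the path of $P_{i-1}$, according to its value on $K_i$. If the deleted letter is the rung, use (1). The vertices produced lie in $K_{i-1}$ but not on $P_{i-1}$, so by induction they are new. All vertices now present in $K_i$ lie on $P_i$. ∎

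For a path we call this process a *sort*. The letters are treated in the order of a list, and each is sent to the front or back of the untreated part of the word.

**Lemma 3.** *Let $b$ be large, and let a ladder spanning $K$ have more than $5b$ letters after its rung. Divide the first $4b$ of these into blocks of four, and call the subcubes spanned by the first $5b$ of them* fibres. *Let $H\subset K$ have even size. Suppose that each fibre contains at most $b$ elements of $H$, and that these all read $0100$ on some one block, relative to the base. Then the ladder can be rebuilt to have vertex set $K\setminus H$.*

*Proof.* Given a word $Wk$, we can sweep the half-cube $k=0$ from $W$ to $W'$, move $k$ to the front, and then sweep the half-cube $k=1$ from $W'$. The result is a sweep whose vertex set is the union of the two vertex sets. The same works for $kW$, starting with $k=1$.

We can therefore peel letters from the ends until a chosen subword $J$ remains, and sweep the subcubes parallel to $J$ in succession. Each starts from the order of $J$ left by its predecessor. Every peeled letter except the first moves an even number of times and returns to its place.

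The sweeps
$$xyz,\ yxz,\ yzx,\ zyx,\ zxy\qquad\text{and}\qquad xyz,\ xzy,\ zxy,\ zyx,\ yzx$$
cover a 3-cube and rotate its word in opposite directions. So a run of two or more 3-cubes can produce any rotation, including the identity. Stopping the second sweep one step early reverses the word and omits only $010$.

Now let $J$ consist of the blocks and one extra letter, and sweep the $J$-cubes on each side of the ladder. In a $J$-cube meeting $H$, let $xyzt$ be the given block. Peel down to $xyz$, taking the extra letter first and $t$ last. The successive 3-cubes have $t=0,1,1,0,0,1,1,0,\dots$, so no maximal run of 3-cubes avoiding $H$ has length one. We can thus omit exactly the elements of $H$, reversing $xyz$ once for each and leaving the other blocks unchanged. Reversal does not affect the pattern $0100$.

In a $J$-cube avoiding $H$ we can leave the blocks unchanged, or rotate any three consecutive letters among them. If we make no such rotations, the final words on the two sides differ by an even permutation of the block letters, since $|H|$ is even. A fibre consists of $2^{b-1}$ consecutive $J$-cubes, so it contains $16b^2$ consecutive ones avoiding $H$. Use such a run on one side to perform that permutation. ∎

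## 4 Tiles and necks

We write "polylog" for $(\log n)^{O(1)}$. An event is *unlikely* if its probability is $(\log n)^{-\omega(1)}$, and *negligible* if its probability is $n^{-\omega(1)}$. Put
$$s_1=\lceil\sqrt{\log n}\rceil,\qquad s_0=\lceil\log^{20}n\rceil,\qquad T=s_0^2 .$$

**Lemma 4.** *If $k\ge1$ and $3k\le|x|\le n-3k$, then for any $x'$ only $O(k)$ elements $g\in G$ satisfy $|x\oplus gx'|\le k$.*

*Proof.* We may assume $|x|<n/2$. It suffices to bound the set $P$ of translations $h$ with $|x\setminus hx|\le k$. A composition $h$ of $j=\lfloor|x|/3k\rfloor$ of these has $|x\cap hx|\ge2|x|/3$. At most $3|x|/2<n$ translations do so, since $\sum_h|x\cap hx|=|x|^2$. The Cauchy–Davenport theorem gives $j(|P|-1)\le3|x|/2$. ∎

The *context* of a position $i$ consists of the positions $i\pm1,\dots,i\pm4$. Call $i$ a *marker* of $x$ if around $i$ the set $x$ reads
$$1100{*}0011\quad\text{or}\quad0011{*}1100.$$
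Both patterns have difference sequence $010tt010$, and no two such sequences can overlap at a shift of $1$, $2$, $3$ or $4$. Hence markers are at least five apart, and flipping a marker does not change the set $M(x)$ of markers. The vertices obtained from $x$ by flipping markers form a subcube, the *class* of $x$. Its *depth* is
$$d(x)=\min_\sigma|M(x)\setminus\sigma M(x)|,$$
where $\sigma$ ranges over the reflections. One flip changes the depth by at most $8$.

The group $G$ acts freely on classes of positive depth. Cut each class of depth $d\ge s_1$ into parallel subcubes of dimension $\min(d,s_0)$, in a $G$-invariant way. These subcubes are the *tiles*. A tile is *large* if its dimension is at least $s_0/2$, and *small* otherwise. The *cells* are the tiles and the remaining single vertices. If $1/w(x)$ is the size of the cell of $x$, then
$$w(x\oplus A)\le2^{s_1+8|A|}w(x).\tag{2}$$

By *noise* we mean a uniformly random subset of a random set of letters whose distribution is invariant under all permutations.

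**Lemma 5.** *Let $N$ be noise.*

*(i) $\mathbb E\,w(x\oplus N)\le n^4w(x)$.*

*(ii) If $d(x)\ge h$ with $h\in\{s_0,2s_0\}$, then the event $d(x\oplus N)<h/2$ is negligible.*

*(iii) Suppose that $\Omega(T)$ positions are each a marker of some, but not all, vertices of a subcube. Then a random vertex of the subcube has depth below $2s_0$ with negligible probability.*

*Proof.* For (i) and (ii) it suffices to show that $\mathbb E\,2^{-d(x\oplus N)}\le n^32^{-h}$ for $h=\min(d(x),2s_0)$. Condition on the size $\lambda n$ of the random set. At the cost of a factor $n+1$, we may flip letters independently with probability $\lambda/2$. Fix $\sigma$, and let $X=|M\setminus\sigma M|$ after the flips.

If $\lambda\le s_0^{-2}$, choose $h$ original elements of $M\setminus\sigma M$. They depend on at most $16h$ letters, and each flip destroys at most $16$ of them. Thus $\mathbb E\,2^{-X}\le2^{-h}(1+2^{16}\lambda)^{16h}\le2^{1-h}$.

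Otherwise, choose $\Omega(n)$ positions $i$ so that the contexts of all the $i$ and $\sigma i$ are disjoint. Each contributes to $X$ independently with probability at least $(\lambda/2)^{16}$, which gives the same bound. Now sum over $\sigma$.

For (iii), choose $\Omega(T)$ of the given positions with the same disjointness property. Independently for each, exactly one of $i,\sigma i$ is a marker with probability at least $2^{-8}$. Apply the Chernoff bound. ∎

The next definition provides a way to move from small depth to large depth without crowding. Suppose $d(x)<2s_0$, and put $\theta_j=n^{(j+1)/5}$. The *type* of $x$ is the least $j\in\{0,\dots,4\}$ for which at least $\theta_j$ contexts are within Hamming distance $j$ of a marker pattern.

- If $j\ge1$, the *sites* of $x$ are the positions whose contexts are at distance exactly $j$. The letters of a site are $j$ letters whose flips make it a marker.
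- If $j=0$, fix a reflection $\sigma$ attaining $d(x)$. The sites are the positions $i\in M(x)\cap\sigma M(x)$, and site $i$ has the single letter $i+1$.

There are at least $\theta_j/2$ sites. A *neck* of $x$ is the list of the letters of $T$ independent random sites, beginning with one letter from each site. These $T$ *first letters* are independent and have point probabilities $O(n^{-1/5})$. A *plain neck* is just a list of $T$ independent uniform letters, each regarded as its own site.

Necks are *separated* if their sites, together with the $\sigma$-images of sites of type $0$, are more than $8$ apart from one another and from the special letters specified in Section 6. For boundedly many necks and polylog special letters, failure of separation is unlikely.

## 5 A Gray code for the mirror

A reflection $\sigma$ *splits* the pair $\{i,\sigma i\}$ in $y$ if $y$ contains exactly one of two distinct letters $i,\sigma i$. Call $x\in\mathcal P$ a *progression* if the set of pairs missing from $x$ is $\{\pm jg:j\in I\}$ for some $g\neq0$ and some interval $I\subseteq\{1,\dots,m\}$.

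Suppose that a reflection $\sigma$ with centre $a\ne0$ splits at most one pair in a side vertex $y$. Consecutive terms of $0,2a,-2a,4a,-4a,\dots,a$ are exchanged alternately by $\sigma$ and $\rho$, so membership in $y$ changes at most twice along this sequence. Consequently:

$(*)$ *Both ends of the step of $y$ are progressions. If $\sigma$ splits exactly one pair, then $a\in y$.*

Given a set $D$ of directions of $\mathcal P$, call the subcubes they span *$D$-cubes*. An edge of a $D$-cube is *faulty* if, in its side vertex, some reflection with centre $a\neq0$ splits no pair, or splits only a pair $a\pm d$ with $\pm d\in D$.

**Lemma 6.** *There is a set $D$ of $100$ directions, including $\pm1$ and $\pm m$, such that every $D$-cube has fewer than $2^{20}$ progressions and at most $80$ faulty edges not incident with $\{0\}$ or $\mathbb Z_n$. Moreover, the only progression with more than three elements in the $D$-cube of $\{0\}$ is $\{0,\pm1,\pm m\}$.*

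*Proof.* Choose the other $98$ directions at random. With high probability, they and the number $1$ satisfy no non-trivial linear relation with integer coefficients of size at most $1000$. Note that $m=-1/2$. Describe a vertex by its set $Y$ of missing pairs, and its $D$-cube by $X=Y\setminus D$.

For a given progression $Y$, only $O(1)$ progressions $Y'$ have $|Y\oplus Y'|\le100$, share two pairs with $Y$, and have a non-member in common with $Y$. There are three cases.

- If $|Y|\le10^4$, the two shared pairs leave $O(1)$ choices.
- If $m-|Y|\le10^4$, the complement of $Y'$ consists of bounded multiples of $g/2$, so the common non-member leaves $O(1)$ choices.
- Otherwise Lemma 4 leaves $O(1)$ choices for $g$, and each allows $O(1)$ intervals.

The union of these sets $Y\oplus Y'$ contains four of the random directions with probability $O(n^{-4})$. There are at most $n^3$ progressions. So we may assume that, when $|X|\ge2$ and the $D$-cube does not contain $\{0\}$, all its progressions lie in a 5-cube. A 5-cube has $80$ edges, so $(*)$ settles this case.

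In the $D$-cube of $\{0\}$, the elements of a progression are multiples $jg/2$ with $|j|\le200$. The absence of relations gives the last assertion, and with it the bounds for this cube.

Finally let $|X|\le1$. Each pair of a progression with $|Y|\ge3$ occurs in a three-term relation $\pm u\pm v=\pm2u'$. A faulty edge between $|Y|=1$ and $|Y|=2$ has a side vertex missing $\{u,-u,d\}$, where $3u\pm d$ is $0$ or $2d'$ with $\pm d'\in D$. If $X=\emptyset$, these relations involve no random direction. If $X=\{\pm k\}$, all relations involving $k$ involve the same random directions, at most two, since otherwise we could eliminate $k$. Thus the faulty edges in question, and the progressions with $|Y|\ge3$, lie in a 4-cube. ∎

Order the directions of $\mathcal P$ so that those of $D$ occupy places $m,m-3,m-6,\dots$ and the others are in random order. Represent them by letters $e_1,\dots,e_m$, and put $e_{m+i}=-e_i$, with indices modulo $2m$. Write $[i,j]=\{e_i,\dots,e_j\}$.

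Choose $x_*\in\mathcal P$ at random subject to three conditions: it omits $\pm e_1$, it has an odd number of pairs, and it has an odd number of pairs outside $D$. Let $\gamma$ be the geodesic from $x_*$ to its antipode $x^*$ that uses the directions in this order.

The *cap* consists of the triangular grid
$$x_*\oplus[1,i]\oplus[m+1,m+j]\qquad(0\le j\le i\le m)$$
and the ladder $\Lambda_1=(x_*;e_1\cdots e_{2m})$. It lies between the subdivided path $\gamma$ and the *outer path* $(x_*;e_2\cdots e_{2m}e_1)$. We fix the order and $x_*$ so that the following hold for both signs of $e_m$.

- **(G1)** Every $x_*\oplus[i,j]$ has at least $n/200$ markers, and at least $T/200$ of them have contexts meeting $[1,T]$.
- **(G2)** $d(x_*\oplus[1,j])\ge T^2$, unless $j$ is within $T^3$ of $0$, $m$ or $2m$.
- **(G3)** $|v\oplus gv'|\ge n/100$ for all cap vertices $v,v'$ and all $g\notin\{1,\rho\}$.

Each failure is negligible by the Chernoff bound, because different pairs of $x_*$ are independent before conditioning, and $gi=\pm i$ for only $O(1)$ letters when $g\notin\{1,\rho\}$. The reflection $\rho$ in (G2) needs one more observation. By the random order, there are $\Omega(T^3)$ positions $i$ for which exactly one of $i+1,i+2$ lies in a pair split in $[1,j]$. For these, $i$ and $-i$ cannot both be markers.

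For the second border we take the $\tau$-image of an independent choice. We may assume that all $G$-images of the first cap are at distance at least $n/100$ from the second.

We need two published results. For $c\ge5$, any path with at most $2c-4$ edges in $Q_c$ is the final segment of a Hamilton path, starting at any prescribed vertex off the path and at odd distance from its last vertex [3]. After at most $c-3$ edges are deleted, $Q_c$ still has a Hamilton path between any two vertices of opposite parity. If one vertex is deleted as well, there is a Hamilton path between any two vertices of the other parity [15].

**Lemma 7.** *There is a mirror path containing $\gamma$ with the following properties.*

*(i) It begins $\{0\},\{0,\pm1\},\{0,\pm1,\pm k\},\{0,\pm k\}$, where $\pm k\in D$.*

*(ii) Its parts from $\{0\}$ to $x_*$, and from $\mathbb Z_n$ back to $x^*$, pass through antipodal sequences of distinct $D$-cubes. The only step at $x_*$ or $x^*$ with direction outside $D$ is the first step of $\gamma$.*

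*(iii) Its side vertices, other than the first and last, lie in distinct free orbits. These differ from the corresponding orbits of the second border. A side vertex missing only three letters has its direction in $D$.*

*Proof.* Contract the $D$-cubes, and split the resulting cube along $\pm e_1$. By [3], the half containing $\mathbb Z_n$ has a Hamilton path that starts at the cube of $\mathbb Z_n$ and ends by following $\gamma$. The second part of our path follows this sequence of cubes, and the first part follows the antipodal sequence.

Use [15] inside each cube to avoid faulty edges, and leave each cube at a vertex that is not a progression. In the cube of $\mathbb Z_n$, delete that vertex and start at $q$. In the cube of $\{0\}$, first cover the half without $\pm m$ by a reflected Gray code beginning as in (i), and then apply [15] to the other half. The first part enters every cube at an even vertex and leaves it at an odd one, so it can end at $x_*$.

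The second part starts at an odd vertex because $m$ is odd. It must also avoid the vertices of $\gamma$ before $x^*$. By (G3), the cubes meeting $\gamma$ contain no progressions. We enter the first of them with parity opposite to its first vertex $v$ on $\gamma$, and we maintain this property as follows.

If $v$ is the only vertex of $\gamma$ in the cube, traverse the cube minus $v$, and leave towards a vertex not on $\gamma$. If $\gamma$ has a second vertex $v'$ there, traverse the cube minus $v$ towards $v'$, and stop one step early unless $v'=x^*$. The next cube then meets $\gamma$ only in the neighbour of $v'$, so we enter it off $\gamma$.

Property (iii) follows from $(*)$ and the definition of a faulty edge. For the comparison between borders, note that a side vertex of the second border omits the centre of its reflection. ∎

## 6 The skeleton

We now build a random patch, the *skeleton*. It has two cables, which follow the borders, and a trunk with many branches.

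**The cables.** Two walkers, left and right, start at $p$ and $q$ and move along the border to $x_*$ and $x^*$. The left walker first moves to $\{0,\pm1\}$. Then, repeatedly, the left walker traverses its $D$-cube, the right walker traverses its own, and each in turn steps into the next cube.

A *state* consists of the two positions and a multiset of letters leading from one to the other. The first state has every letter except $0$ and $-m$, with $1$ and $m$ taken twice. The first move adds a letter $-1$, and the third move removes it together with one copy of $1$. These two temporary letters belong to the left walker.

Apart from them, each direction has two letters, and we assign one to each walker. In every other move a walker steps from $x$ in some direction, its letter $k$ of that direction becomes $-k$, and we choose $x\oplus k$ as the side vertex. In the last state every non-zero letter occurs once.

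The *special* letters of a state are $0$ and the letters whose directions lie in $D$ or belong to a move into or out of the state. They include all repeated letters. The two positions are complementary outside the special letters.

Start with the outer path of the cap, and run through the states backwards. In each state, sort the path twice and then undo the move that led to the state. Undoing the third move prefixes two letters. Undoing any other move negates or removes a *step letter*, which must be at the appropriate end of the word. Each sort uses the following list, with repetitions skipped:

1. the step letter, in the second sort only;
2. a fresh neck of the left position;
3. the special letters, starting with the step letter;
4. the remaining letters, in the order of a random permutation of $\mathbb Z_n$.

Non-special letters go to the front or back by fair coins. Special letters go to their walker's end, with one exception: from just before the temporary letters appear, the other copies of $1$ and $-1$ go to the right. The word produced by a sort depends only on its own list and coins.

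Equal letters always stay within $O(T)$ places of opposite ends. A vertex using neither copy is near the left end, and a vertex using both is near the right end. So Lemma 2 applies with the copies treated as distinct letters.

Build the second cable in the same way, transported by $\tau$. For the last sorts of the two cables, use a common list and common sides, taking the special letters of both. The only difference is that the first neck letter goes to opposite ends in the two sorts. Join the two final paths by moving that letter from one end to the other.

The resulting patch satisfies Lemma 1(ii). Indeed, consider the strands crossing the middle path. The first cable joins $k$ to $-k$ and joins the two copies of $m$. The second joins $k$ to $1-k$ and joins the two copies of $1$. The left copy of $1$ and the right copy of $m$ lead to the two unpaired boundary edges. So the strands are traversed in the order
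$$1,\,1,\,-1,\,2,\,-2,\,\dots,\,m-1,\,1-m,\,m,\,m.$$
All later changes rebuild ladders, and so preserve this property.

**The trunk.** Starting from $\Lambda_1$ in the first cap, apply (1) repeatedly. At step $t$ we pass from $\Lambda_t=(u_t;e_t\cdots e_{t+2m-1})$ to $\Lambda_{t+1}$, resetting coordinate $e_t$ of the base by a fair coin. The vertices produced are
$$V_t=\{u_t\oplus[t+2,j],\ u_t\oplus e_t\oplus[t+2,j]\ :\ t+2\le j<t+2m\}.$$
A *lap* consists of $2m$ steps. After the first lap, three consecutive laps are allotted to each of the following *tasks*. In each task $x$ is a random vertex of the cell concerned, and $a_1,a_2,\dots$ is a neck.

- A *tile task* for each orbit of tiles. Its target is the tile.
- An *exit task* for each free orbit of cells of depth below $2s_0$. Its target is the 3-cube at $x$ with letters $a_1,a_2,a_3$, and its domino is to be $\{x,x\oplus a_1\}$.
- A *link task* for each orbit of tiles of dimension $s_0$, each letter $i$ that is not a direction of the tile, and each assignment of values to the at most two tile directions within distance $4$ of $i$. Here $x$ obeys the assignment, which determines the class of $x\oplus i$. We keep the task only if this class has depth at least $s_0$ and is not the image of the class of $x$ under any $g\ne1$. The target is the 3-cube at $x$ with letters $i,a_1,a_2$, and its domino is to be $\{x,x\oplus i\}$.

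The neck is plain for link tasks and for cells of depth at least $2s_0$. Otherwise it is a neck of $x$. The special letters of a task are the directions of its cell, and $i$ if present. Choose the orbit representative so that $0\in x$ and $0$ is not special.

**The branches.** For each task, fix a step $t$ in its middle lap such that $e_{t-1},\dots,e_{t+3}$ are not special. If $u_{t+1}=u_t\oplus e_t$, then (1) leaves a spare ladder $\Lambda'=(u_t;e_{t+1}\cdots e_{t+2m-1})$.

First rebuild $\Lambda'$ by sorting $e_{t+4},\dots,e_{t+2m-2}$ on both sides, with a common random list and fair coins. This puts these letters in uniformly random order. Then project to the target by Lemma 2. Delete $e_{t-1},e_{t+2},e_{t+3}$ first. Delete the other letters in reverse order of first appearance in the list formed by the target letters, the neck, and a random permutation of $\mathbb Z_n$. The final ladder of a tile task is the *port* of that tile.

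We condition each task on the event that it *fits*. This means that

- its neck is separated and avoids $0,e_{t-1},\dots,e_{t+3}$;
- $u_{t+1}=u_t\oplus e_t$;
- $x$ agrees with $u_t\oplus e_{t+2}$ on $e_{t-1},e_t,e_{t+2},e_{t+3}$;
- the final ladder has the required domino, if there is one.

The last condition prescribes the first of three letters and two bits of $u_t$. So fitting depends only on the task's own random choices, and has probability at least $1/400$.

**Lemma 8.** *If $0<t'-t\le m$, then $V_{t'}$ avoids $V_t$, and if $t'\le m$ it avoids $\Lambda_1$. The vertices produced by a branch at step $t$, together with its domino, are distinct and avoid $V_{t'}$ whenever $|t-t'|\le m$.*

*Proof.* Relative to $u_t$, the vertices of $V_{t'}$ read $01$ on $e_{t'+1},e_{t'+2}$, and those of $V_t$ cannot. The same argument applies to $\Lambda_1$.

The new vertices of a branch avoid $\Lambda'$ and read $001$ on $e_{t-1},e_t,e_{t+2}$, relative to $u_t$. Those of its sort read $1$ on $e_{t+3}$, and those of its projection and domino read $0$. With Lemma 2, this shows that they are distinct.

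For $t'>t$, no vertex of $V_{t'}$ reads $00$ on $e_{t-1},e_t$. For $t'<t-1$, none reads $01$ on $e_t,e_{t+2}$. The vertices of $V_{t-1}\cup V_t$ that read $001$ lie on $\Lambda'$. ∎

## 7 Avoiding collisions

Our random choices form independent *variables*: one for each cable list with its coins, one for the first lap, and one for each task with its laps. We estimate probabilities before conditioning on fitting. For an event using $a$ variables, the conditioning costs a factor of at most $400^a$.

Divide the skeleton vertices outside the borders and ports into *pieces*: the caps, the cable sorts, the laps, the branch sorts and the branch projections. Add both ends of each domino to its projection, except for the end $x$ of an exit from a one-point cell. Each piece uses at most two variables, and each variable is used by $O(1)$ pieces.

The caps, the first sort of each cable and the first lap are the *initial* pieces. Two pieces are *related* if they share a variable or are both initial.

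The vertices of a non-initial piece are among $n^{O(1)}$ random vertices of the following forms.

- In a lap or a branch sort, each is uniform among the sets containing $0$.
- In a projection, each is an *anchor* plus a uniformly random subset of an initial segment of the list that starts with the neck. The anchor is a uniform vertex of the cell, or an end of the domino of a link.
- In a cable sort the same holds, with a border vertex as anchor and with the union of initial segments of the old and new lists. The values of the special letters are prescribed. To see this, note that a prefix of the old word is either the set of front letters of an initial segment of its list, or the complement of the set of back letters.

A vertex of the last two forms is *near* if no segment exhausts its neck, and *poor* if each segment has fewer than $T$ neck letters. All other vertices are called *far* and *rich*, respectively. A piece has only polylog near vertices, and a rich vertex has at least $T$ coordinates given by independent coins. Beyond the necks, the segments contribute noise with $O(1)$ letters excluded. The exclusions increase probabilities by at most a constant factor.

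In the first lap and the first sorts, a vertex is an interval $x_*\oplus[i,j]$ with some coordinates reset by coins and $O(1)$ others changed. Here call a vertex poor if it has fewer than $T$ coins. Call it near if it has at most $6T$ coins and $j$ is within $T^3$ of $0$, $m$ or $2m$.

A piece is *sound* if its necks are separated and its far vertices lie in large tiles. The caps count as sound. Let $\mu(y)$ be the expected number of pairs $(v,g)$ with $gv=y$, where $v$ is a vertex of a sound non-initial piece and $g\in G$.

**Lemma 9.** *We have $\mu(y)\le n^{-1/6}$ on one-point cells, $\mu(y)\le2w(y)$ on small tiles, and $\mu(y)\le n^{O(1)}w(y)$ on large tiles. For every $y$, the ends $x\oplus a_1$ of exits with separated necks contribute at most $n^{-1/6}w(y)$.*

*Proof.* Consider first the pieces whose necks are not plain, together with their $G$-images, and ignore the noise. Suppose $y=z\oplus A$, where $z$ is an anchor and $A$ is a set of neck letters touching $h$ sites. We claim that $y$ leaves at most $n^{-1/5+o(1)}\theta_j$ possibilities for a touched site of type $j$.

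If the neck belongs to $x$, then $y$ is within polylog distance of $x$ or its complement. For $j\ge1$, the context of a touched site is within distance $j-1$ of a marker pattern in $y$, and $y$ has at most $2\theta_{j-1}$ such contexts. For $j=0$, a touched site lies in $\sigma M(y)\setminus M(y)$, which has polylog size. Since $n^{1/5}/2\le|M(y)|\le n/5$, Lemma 4 leaves polylog choices for $\sigma$. This proves the claim.

A given site is selected with probability $O(T/\theta_j)$. The set $A$ determines $z$. The cell of $z$ anchors $O(1)$ of these pieces, and each anchor takes the value $z$ with probability at most $w(z)$. (Border vertices are one-point cells.) By (2), the sets $A$ touching $h$ sites contribute at most
$$n^{o(1)}\big(n^{-1/5+o(1)}\big)^h\,w(y).\tag{3}$$
Summing over $h\ge1$ and over the near vertices gives $n^{-1/5+o(1)}w(y)$. This proves the last assertion. The only near vertices with $h=0$ that belong to these pieces are the ends $x$ of exits from tiles, which contribute at most $w(y)$.

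A far vertex exhausts a neck, and each site of that neck is untouched with probability at most $1/2$. So (3) gains a factor $2^{h-T}$, for every $h\ge0$. By (2) and Lemma 5(i), the special letters, the noise and the number of vertices cost a factor $n^{O(1)}$. The total is at most $n^{O(1)}2^{-T}w(y)$.

An anchor with a plain neck has point probabilities at most $4\cdot2^{-s_0}$, and each vertex can anchor $O(n)$ such tasks. Adding noise does not increase the maximum density. Finally, Lemma 5 gives $\sum_xw(x)\le n^42^{n-s_0}$, so there are at most $n^{O(1)}2^{n-s_0}$ tasks. Hence plain necks, laps and branch sorts contribute at most $n^{O(1)}2^{-s_0}$. ∎

For a tile of dimension $s$, put $b=\lfloor\sqrt s\rfloor$ and $r=\lfloor s^{1/10}\rfloor$. Thus probability $2^{-r}$ is unlikely for every tile and negligible for large tiles. Two vertices are *close* if they are equal, or lie in one tile at distance at most $5b$. At most $2^{s/2}$ vertices are close to a given vertex of the tile.

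**Lemma 10.** *Let $\Pi,\Pi'$ be related pieces, possibly equal. Uniformly with probability $1-o(1)$, the following hold.*

1. *$\Pi$ is sound.*
2. *A vertex of $\Pi$ in a tile has $O(r^2)$ vertices of $\Pi$ within distance $r$.*
3. *No $v\in\Pi$ shares a cell with $gv'$, for $v'\in\Pi'$ and $g\ne1$.*
4. *No $v\in\Pi$ is a palindrome, is an image of a side vertex, or is close to an image of a cap vertex.*
5. *No $v\in\Pi$ lies in an image of a tile whose tile task is used by $\Pi$.*
6. *Different vertices of $\Pi\cup\Pi'$ have different labels.*

*For initial pieces at the first cap and $g\in\{1,\rho\}$, the assertions about sharing a cell and being close are weakened to exclude only coincidences. The corresponding exception is made at the second cap.*

*Proof.* We first treat non-initial pieces.

*Soundness and growth.* Assertion 1 follows from Lemma 5(ii), preceded by Lemma 5(iii) if the neck is not plain.

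For assertion 2, each stage or trunk step produces vertices on $O(1)$ geodesics, so it has $O(r)$ vertices in a ball of radius $r$. Compare $v$ with a stage $j$ steps away, using the $j-O(1)$ letters with coins that are treated in between. There the difference is a uniformly random vector plus one of $O(j^2)$ patterns. The probability that some stage with $j\ge20r$ comes within distance $r$ of $v$ is therefore at most $2^{-r}$. Summing over the possible $r$, the failure is unlikely for a near vertex and negligible for a far one.

*Assertions 3–5 for rich vertices.* Condition on the lists and the vertices $x$, and in a branch on the coins of its sort. Each coordinate of each vertex now depends only on coins attached to that letter. If $v$ is rich and $g\neq1$, choose a set $J$ of at least $T/4$ of its coin coordinates with $J\cap g^{-1}J=\emptyset$. Then $v\oplus gv'$ is uniform on $J$, so the event $|v\oplus gv'|\le s_0$ is negligible. This covers $v'=v$ and port vertices $v'$. The same bound holds for the distance from $v$ to any fixed vertex.

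Lemma 2 gives assertion 5 for a projection and its own tile. For laps and branch sorts, assertion 5 follows from uniformity.

*Assertions 3–5 for poor vertices.* There are only polylog poor vertices, so it suffices that each failure is unlikely. Condition on the anchors, all of which have size between $2$ and $n-2$. Let $v=z\oplus A$ and $v'=z'\oplus A'$, where $A,A'$ are sets of first letters, and suppose $a\in A$. Then $y=v\oplus a$ is independent of $a$. It is unlikely that $a$ is a direction of the cell of $v$, since that cell would then be the cell of $y$.

If $v$ and $gv'$ share a cell, then $|z\oplus gz'|\le5T$. When $15T\le|z|\le n-15T$, Lemma 4 confines $g$ to a polylog set determined by $z,z'$. The same conclusion holds otherwise, as we now show. By complementation assume $|z|<15T$. Barring an unlikely event, the first letters are more than $8$ from one another and from $z\cup z'$, and no difference between a first letter and another element of $v$ is a difference of $z'$.

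Two elements of $z'$ are not directions of the cell of $v'$. Indeed $|z'|\ge2$, and if $v'$ has a marker then its four elements in that context belong to $z'$. The map $g$ sends these two elements into $v$, and hence into $z$. This leaves polylog choices for $g$.

For each such $g\ne1$, it is unlikely that $a\in(z\oplus gz')\cup gA'$. Otherwise $a\in v\oplus gv'$, so $a$ is a direction of the cell of $v$. This proves assertion 3. Taking $v'$ on the port proves assertion 5.

For assertion 4, only polylog images $u$ of cap vertices lie within distance $s_0+1$ of $y$, by (G3). If $v$ is close to $u$, then $a\in y\oplus u$ or $a$ is a direction of the cell of $v$. Both are unlikely.

Next, barring an unlikely event, $2\le|y|\le n-2$. Then only $O(1)$ letters $a$ make $y\oplus a$ a palindrome or an image of a side vertex. If $3\le|y|\le n-3$, the reflection concerned splits at most two pairs in $y$. There are $O(1)$ such reflections, by Lemma 4 or, for bounded size or co-size, directly. Each allows $O(1)$ letters, since a mirror path has maximum degree two. If $|y|$ is $2$ or $n-2$, use the last sentence of Lemma 7(iii): only $O(1)$ triples $\{u,-u,d\}$ with $\pm d\in D$ contain a given difference.

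The vertices with $A=\emptyset$ are domino ends lying in tiles. They satisfy assertion 3 among themselves by the definition of the tasks. Their point probabilities are at most $4\cdot2^{-s}$, which gives assertion 4.

*Assertion 6.* For the trunk and branches, Lemma 8 covers steps at most $m$ apart. At greater separation one vertex has $\Omega(n)$ coins not used by the other. A single sort is covered by Lemma 2, and the last sorts of the two cables differ in the first neck letter. It remains to compare a vertex $v'$ of a sort ending at a path $P$ with a vertex $v$ produced by the next sort.

If $v$ has at least $T$ new coins, equality is negligible. Suppose next that $v$ arises by moving the step letter $k$, say to the front. Relative to the left end, $v$ consists of $k$ and a proper initial part of the front neck letters of $P$. If $v'$ contains $k$, then it contains either all those neck letters, or all the front neck letters of the preceding word. In the first sort of a cable, the second alternative is replaced by a long prefix of the outer path. So $v\ne v'$, barring an unlikely event.

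In the remaining case, $v$ is off $P$ and is obtained from a vertex of $P$ by flipping some new first letters, at least one, and perhaps some special letters. Consider the letters still untreated when $v'$ is produced.

Suppose $v'$ uses at least $10T$ of them and omits at least $10T$. Barring a negligible event, each of these two groups contains $3T$ front letters and $3T$ back letters of $P$. Then $v'$ is at distance more than $2T$ from $P$, so $v\neq v'$.

Otherwise $v'$ differs from a vertex of $P$ only in the set $F$ of letters that are special, or are at some stage among the first or last $10T$ untreated letters. A non-neck letter in place $i$ from an end of the old word qualifies at that end with probability $O(T/i)$. Hence $\mathbb E|F|$ is polylog. If $v=v'$, then the letters flipped in the two descriptions together form a segment of $P$. As $v$ is off $P$, some new first letter must then lie in $F$, or next to a letter of $F$ in $P$. This is unlikely.

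*Initial pieces.* The growth argument and the argument for rich vertices apply unchanged. The caps satisfy assertion 2 because a cap is an isometric grid together with a ladder. A far vertex with at most $6T$ coins lies in a large tile by (G2). One with more coins does so by (G1) and Lemma 5(iii), barring a negligible event.

Poor vertices lie within distance $O(T)$ of a cap, so by (G3) only $g\in\{1,\rho\}$ remains. A poor vertex of a first sort can share a cell with an image of a poor vertex of the next sort only near $x_*$ or $x^*$. There the preceding arguments apply.

Write the remaining vertices as $x_*\oplus S$, and call $i$ an *ascent* if $e_i\notin S$ and $e_{i+1}\in S$. The reflection $\rho$ shifts ascents by $m$.

- Grid vertices have ascents only at $0$ and $m$. The grid meets its mirror image only in $\gamma$.
- The other vertices of $\Lambda_1$, and the poor trunk vertices, have an ascent in $\{1,\dots,T+2\}$ and none outside $\{0,\dots,T+2\}$.
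- A poor vertex of the first sort has an ascent beside one of the random first letters. All its ascents are of this kind or equal to $1$.

Barring an unlikely event, these descriptions exclude all remaining coincidences, including those with mirror images.

In the second case, if $\rho$ splits only one pair, then $S$ is $\{e_i\}$ with $2\le i\le T+3$, or $[1,2m]\setminus\{e_i\}$ with $i\le T+3$. Neither gives a side vertex, by Lemma 7(ii). In the third case, near vertices avoid the side vertices by the argument for assertion 4, and far vertices lie in tiles. ∎

Direct an arc from each orbit of cells with an exit task to the orbit of the cell containing $x\oplus a_1$. This defines the *exit graph*.

**Lemma 11.** *The random choices can be made so that the following hold.*

*(i) Apart from the mirror paths, the skeleton vertices and the domino ends belonging to pieces lie in distinct free orbits.*

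*(ii) In each tile with a port, the images of the vertices of pieces satisfy the fibre condition of Lemma 3.*

*(iii) The exit graph has no directed cycle.*

*Proof.* We use the following form of the Lovász local lemma [1]. Suppose each event $B$ depends on $a(B)\ge1$ independent variables. If for each variable the sum of $2^{a(B)}\Pr(B)$ over the events using it is at most $1/2$, then all the events can be avoided. (Take weights $2^{a(B)}\Pr(B)$ in the general form.) So it suffices to show that the sums of $800^{a(B)}\Pr(B)$, before conditioning, are $o(1)$. There are four kinds of bad event.

The first is that two related pieces violate Lemma 10. Each variable is used by $O(1)$ such events.

The second is that two unrelated sound pieces have vertices $v,v'$ with $v$ close to some $gv'$. For a given value of $v$, the sum over non-initial pieces containing $v'$ is at most the sum of $\mu(y)$ over the vertices $y$ close to $v$. By Lemma 9 this is $(\log n)^{-\omega(1)}$, and it is $n^{-\omega(1)}$ if $v$ lies in a large tile. Summing over the near and far vertices of a piece gives $o(1)$. The events involving a random initial piece have total probability $o(1)$, by the same calculation made from that piece. Caps are covered by assertion 4.

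The third involves related sound pieces $\Pi,\Pi'$ and a tile whose tile task is used by neither. It occurs if an image of a vertex of $\Pi$ lies in the tile and reads $0100$ on fewer than $b/32$ blocks of the port. It also occurs if images of vertices of $\Pi$ and $\Pi'$ lie in one fibre at distance more than $r$.

The base and order of the port are uniform and independent of both pieces. So, for given vertices, these probabilities are at most $e^{-\Omega(b)}$ and $(5b/s)^r$, both below $2^{-r}$. A sound piece has polylog images of vertices in a small tile. Thus the sum for a variable of $\Pi$ is $o(1)$, as before. For the variable of the tile, Lemma 9 bounds the expected number of relevant pairs of vertices by polylog if the tile is small, and by $n^{O(1)}$ if it is large. This sum is also $o(1)$.

The fourth is that the exits of $\ell\ge1$ given orbits, with separated necks, form a cycle. By Lemma 9, the expected in-degree of each orbit is at most $n^{-1/6}$. So the cycles through a given orbit contribute at most $\sum_{\ell\geq1}(800n^{-1/6})^\ell=o(1)$.

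Avoid all these events. Then (iii) holds. The images lying in one fibre are pairwise close, so they come from $O(1)$ related pieces, each through at most two elements of $G$. They are within distance $r$ of one another. By assertion 2 there are $O(r^2)$ of them, and together they differ on $O(r^3)<b/32$ letters. Hence they all read $0100$ on some one block, which proves (ii). In particular they avoid the port. With the first two kinds of event and Lemma 7(iii), this proves (i). ∎

## 8 Simple dihedral Venn diagrams

*Proof of Theorem 1(b).* Call a free orbit *missing* if it has no vertex in the current patch. We first arrange that the skeleton misses an even number of orbits.

The number of vertices of a patch is one plus its number of squares plus half its boundary length. The number of squares with letters $i,j$ is congruent modulo $2$ to the winding number of the boundary projected to those two coordinates. So the parity in question depends only on the borders. Changing the sign of $e_m$ in the first cap alters one border by one square, which changes this parity. Choose the correct sign, and then take the skeleton given by Lemma 11.

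Call an orbit of cells *odd* if it contains an odd number of missing orbits. Go through the orbits with exit tasks in an order compatible with the exit graph. Whenever the current orbit is odd, add its domino. Both ends are missing at that moment, by Lemma 11(i) and, for a one-point cell, by oddness. Afterwards no one-point cell is missing. All odd orbits now consist of tiles of depth at least $2s_0$, and their number is even.

Any two vertices of depth at least $2s_0$ are joined by a path through vertices of depth at least $s_0$. To see this, reset the coordinates of one of them by fair coins, in random order. By Lemma 5(ii), it can reach more than half of $Q_n$ by such paths, and so can the other.

Consider the graph whose vertices are the orbits of tiles and whose edges are the link dominoes. It connects the tiles within each class of depth at least $s_0$. It also connects any two adjacent such classes that lie in different orbits. So all the odd orbits lie in one component. Pair them by paths, and add the dominoes used an odd number of times. Now no orbit is odd.

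In each tile with a port, let $H$ be the set of vertices off the port whose orbits are already present. The tile and the port both have even size, so $|H|$ is even. The fibre condition passes to subsets, so Lemma 11(ii) lets us rebuild the port by Lemma 3. This adds exactly one vertex from each missing orbit meeting the tile.

The final patch satisfies both conditions of Lemma 1. ∎

## 9 Final thoughts

The conjecture of Mamakani and Ruskey is true for drawings with convex curves. The mirror visits $2^{m+1}$ regions, and with convex curves it can use each of the $m+1$ directions at most twice. This forces $n\le3$.

The lower bound on $n$ required by our proof is enormous, and we have not tried to reduce it. We do not know the smallest prime $n>3$ with a simple dihedral diagram. Lemma 1 reduces that question to filling a single sector, and the local search of [4] may be able to find an example small enough to draw.
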